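\documentclass[a4paper,leqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{PropDef}[Thm]{Proposition and Definition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}

\begin{document}

\title[Bogomolov's inequality on Fano varieties]{Bogomolov's inequality and free curves on Fano varieties in positive characteristic}
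\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every positive characteristic, we construct smooth Fano varieties of Picard rank one on which Bogomolov's inequality fails. In characteristic two the examples begin in dimension four, which is optimal, and the construction also gives a Calabi--Yau threefold. These Fano varieties contain no free rational curve, so they answer Koll\'ar's question on separable rational connectedness in the negative. Their structure sheaves have Euler characteristic zero.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Main results}
Let $X$ be a smooth projective variety of dimension $n\ge2$ with an ample line bundle $L$. The discriminant of a torsion-free sheaf $E$ of rank $r$ is
\[
\Delta(E)=2r\,c_2(E)-(r-1)\,c_1(E)^2 .
\]
We say that \emph{Bogomolov's inequality holds} on $(X,L)$ if $\Delta(E)\cdot L^{n-2}\ge0$ for every slope-semistable $E$. This is always so in characteristic zero. In characteristic $p$ it fails on some surfaces of positive Kodaira dimension. We settle the question of whether it can also fail on Fano varieties and on Calabi--Yau threefolds.

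\begin{Thm}\label{thm:main1}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let $n\ge 3p-2$. There exist a smooth Fano variety $X$ over $k$ of dimension $n$ and Picard rank one, an ample line bundle $L$, and a slope-stable vector bundle $E$ of rank two on $X$ with
\[
\Delta(E)\cdot L^{n-2}=-2 .
\]
\end{Thm}

For $p=2$ this includes a fourfold. The dimension cannot be lowered: the inequality holds on Fano threefolds of Picard rank one in every characteristic, as observed by Bayer, Lahoz, Macr\`i and Stellari \cite[Remark~2.9]{BLMS}. We do not know whether the bound $3p-2$ is optimal for odd $p$.

In Picard rank one, a single free rational curve implies Bogomolov's inequality (Proposition~\ref{prop:free}). So the varieties of Theorem~\ref{thm:main1} must be very different from Fano varieties in characteristic zero. The next result makes this explicit.

\begin{Thm}\label{thm:main2}
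The Fano variety $X$ in Theorem~\ref{thm:main1} can be chosen with the following properties.
\begin{enumerate}[{\rm (a)}]
\item There is a morphism $L^{p}\to\Omega^1_X$ that vanishes at only finitely many points.
\item There is no free rational curve on $X$. In particular, $X$ is not separably uniruled, and hence not separably rationally connected.
\item We have $H^i(X,\cO_X)\cong k$ for $i=0,3$, and $H^i(X,\cO_X)=0$ for all other $i$.
\end{enumerate}
\end{Thm}

One dimension lower, the canonical class of our examples is numerically trivial.

\begin{Thm}\label{thm:main3}
Let $k$ be an algebraically closed field of characteristic two. There is a smooth projective threefold $X$ over $k$ of Picard rank one, with $\omega_X\cong\cO_X$ and $H^1(X,\cO_X)=H^2(X,\cO_X)=0$, on which Bogomolov's inequality fails in rank two. Moreover, $H^0(X,\Omega^1_X)\neq0$, and $H^1(X,L^{-1})\ne0$ for an ample line bundle $L$.
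\end{Thm}

\subsection*{Background and motivation}
Bogomolov's inequality \cite{Bog} underlies effective restriction theorems, Reider's method, and the construction of tilt-stability \cite{BMT}. By an argument of Mumford it also implies Kodaira vanishing on surfaces, and so it fails on Raynaud's surfaces \cite{Ray}. On del Pezzo and K3 surfaces, on the other hand, it holds in every characteristic. Together with Langer's restriction technique \cite{Lan04}, the case of K3 surfaces gives the result for Fano threefolds quoted above. In higher dimension the surface sections of a Fano variety are usually of general type, and this reasoning no longer applies.

Smooth Fano varieties are rationally chain connected in every characteristic \cite{Cam,KMM}. Koll\'ar asked whether they are always separably rationally connected; see \cite{Kol96} and the discussion in \cite{Zhu}. A related question is whether $H^i(X,\cO_X)=0$ for $i>0$ on every smooth Fano variety; see \cite{Tot}. Theorem~\ref{thm:main2} answers both negatively. We are not aware of earlier smooth counterexamples over an algebraically closed field.

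\subsection*{Prior work}
Langer proved Bogomolov's inequality for strongly semistable sheaves \cite{Lan04}, and for sheaves of rank at most $p$ on varieties that lift to $W_2(k)$ \cite{Lan15}. On arbitrary varieties there are versions with a correction term, due to Langer \cite{Lan04} and Koseki \cite{Kos}.

General Fano complete intersections are separably rationally connected \cite{Zhu,CZ}. Tian related separable rational connectedness to the stability of the tangent bundle \cite{Tian}. In the other direction, Koll\'ar used inseparable cyclic covers to find \emph{singular} Fano varieties that are not separably uniruled \cite{Kol95}. The idea of excluding free curves by a positive line bundle inside a sheaf of differential forms comes from that work.

Kodaira vanishing fails on certain smooth Fano varieties of Picard rank two \cite{LR,Tot}. These are homogeneous and rational. Maddock constructed regular del Pezzo surfaces with $H^1(\cO)\ne0$ over \emph{imperfect} fields, as quotients by foliations \cite{Mad}. On smooth Fano threefolds the structure sheaf has no higher cohomology \cite{SB,Kaw}, so dimension four is also optimal in Theorem~\ref{thm:main2}(c).

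\subsection*{Applications}
Our Fano varieties lift neither to characteristic zero nor to $W_2(k)$, and they carry nonzero global one-forms (Corollary~\ref{cor:applications}). The usual construction of tilt-stability on them breaks down for an explicit range of parameters (Remark~\ref{rem:tilt}).

\subsection*{Approach}
We divide $\PP^{n+1}$ by the derivation $\delta=\sum x_i^2\,\partial/\partial x_i$. The quotient $Z$ is smooth outside a finite set. Since $\delta$ raises degrees, the cotangent sheaf of $Z$ contains an ample line bundle. At the same time, the anticanonical class of $Z$ grows linearly with $n$.

The main point is Proposition~\ref{prop:jets}: the $\delta$-invariant forms of degree $2p$ separate first-order jets on $Z$ away from the finite set. This degree does not depend on $n$. A general invariant form of degree $2p$ therefore cuts out a smooth divisor $X\subset Z$ that misses the singular points, and $X$ is Fano once $n$ is large. The corresponding hypersurface in $\PP^{n+1}$ is allowed to be singular.

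The ingredients have precedents. The relation between inseparable covers of degree $p$, rank two extensions and subsheaves of $\Omega^1$ was developed by Ekedahl \cite{Eke}. His surfaces of general type in characteristic two with $H^1(\omega^{-1})\neq0$ are the closest relatives of our examples that we know. Hirokado obtained a non-liftable Calabi--Yau threefold from the vector field $\sum(x_i^p-x_i)\,\partial/\partial x_i$ \cite{Hir}; for $p=2$ this is $\delta$ in an affine chart. The derivation $x\mapsto x^2$, and the freeness statement in Lemma~\ref{lem:acyclic}, appear in work of Khovanov and Qi \cite{KQ}.

\subsection*{Base field}
Throughout, $k$ is algebraically closed of characteristic $p>0$. Varieties are connected, and points are closed points.

\section{Review on slope stability and free curves}\label{sec:review}

Let $X$ be a smooth projective variety of dimension $n\geq2$ with an ample line bundle $L$. The \emph{slope} of a nonzero torsion-free sheaf $E$ is $\mu(E)=c_1(E)\cdot L^{n-1}/\rk E$. The sheaf is \emph{slope-stable} (resp.\ \emph{slope-semistable}) if $\mu(F)<\mu(E)$ (resp.\ $\mu(F)\le\mu(E)$) for all $F\subset E$ with $0<\rk F<\rk E$. In Picard rank one these notions do not depend on $L$.

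A non-constant morphism $\varphi\colon\PP^1\to X$ is a \emph{free rational curve} if $\varphi^*T_X$ is a sum of line bundles of non-negative degree. Such a curve exists if and only if $X$ is separably uniruled, and then free curves pass through a general point \cite[Theorem~IV.1.9 and Section~II.3]{Kol96}.

The following consequence of known results explains why Theorems~\ref{thm:main1} and~\ref{thm:main2} belong together. It is not needed for their proofs.

\begin{Prop}\label{prop:free}
If $X$ has Picard rank one and contains a free rational curve, then Bogomolov's inequality holds on $X$.
\end{Prop}

\begin{proof}
A subsheaf $F\subset\Omega^1_X$ of rank $r>0$ gives a nonzero morphism $\det F\to\Omega^r_X$. Choose a free curve $\varphi$ through a point where this morphism does not vanish. Then $\deg\varphi^*\det F\le0$, and so $\mu(F)\le0$ by the assumption on the Picard rank. When $\Omega^1_X$ has no subsheaf of positive slope, all Frobenius pull-backs of a semistable sheaf are semistable \cite[Theorem~2.1]{MR}. Sheaves with this property satisfy the inequality \cite[Theorem~3.2]{Lan04}.
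\end{proof}

We will use the Grothendieck--Lefschetz theorem in the following form, which has no smoothness assumption.

\begin{Thm}[{\cite[Expos\'e~XII, Corollaire~3.7]{SGA2}}]\label{thm:lefschetz}
Let $Y\subset\PP^{n+1}$ be a hypersurface with $n\ge3$. Then $\Pic Y=\Z\cdot\cO_Y(1)$.
\end{Thm}

\section{A quotient of projective space}\label{sec:quotient}

In this section we construct the quotient $Z$, a line subbundle of its cotangent bundle, and the linear system that we need.

\subsection*{The derivation}
Fix $n\ge3$, and set $N=n+1$ and $S=k[x_0,\dots,x_N]$. Let
\[
\delta=\sum_{i=0}^N x_i^2\frac{\partial}{\partial x_i}.
\]
This is a derivation of $S$ of degree one, and $\delta^j(x_i)=j!\,x_i^{j+1}$. The operator $\delta^p$ is again a derivation and kills every $x_i$, so $\delta^p=0$. By localization we obtain $k$-linear maps $\delta\colon\cO_{\PP^N}(j)\to\cO_{\PP^N}(j+1)$ satisfying the Leibniz rule.

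\begin{Def}
For $j\in\Z$, set
\[
\cO_Z(j)=\Ker\bigl(\delta\colon\cO_{\PP^N}(j)\to\cO_{\PP^N}(j+1)\bigr).
\]
Let $Z$ be the topological space of $\PP^N$ with the sheaf of rings $\cO_Z=\cO_Z(0)$, and let $\pi\colon\PP^N\to Z$ be the natural morphism.
\end{Def}

The map $\delta$ is linear over the subsheaf of $p$-th powers in $\cO_{\PP^N}$, so $\cO_Z$ is a coherent algebra over this subsheaf. Thus $Z$ is a scheme that is finite over the Frobenius twist of $\PP^N$. It is therefore a projective variety, and $\pi$ is a finite homeomorphism.

For $i\ne j$, let $V_{ij}\subset\PP^N$ be the affine open set where $x_ix_j(x_i-x_j)\ne0$. The complement $\Sigma$ of the union of these sets consists of the points whose nonzero coordinates are all equal. In particular, $\Sigma$ is finite. We write $U=Z\setminus\pi(\Sigma)$.

\subsection*{Local structure}
Fix a chart $V_{ij}=\Spec A$, and let $\Spec B\subset U$ be its image. Put
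\[
\lambda=\Bigl(\frac1{x_j}-\frac1{x_i}\Bigr)^{-1}=\frac{x_ix_j}{x_i-x_j},
\qquad t=-\frac{\lambda}{x_i}.
\]
Then $\lambda$ generates $\cO_{\PP^N}(1)$ on the chart, and $t\in A$. Since $\delta(1/x_i)=\delta(1/x_j)=-1$, we have $\delta\lambda=0$ and $\delta t=\lambda$. Hence $D=\lambda^{-1}\delta$ is a derivation of $A$ with kernel $B$, and
\begin{equation}\label{eq:local}
Dt=1,\qquad D^p=0,\qquad \delta(a\lambda^m)=D(a)\,\lambda^{m+1}\quad(a\in A,\ m\in\Z).
\end{equation}
We set $s=t^p\in B$.

\begin{Lem}\label{lem:local}
The ring $A$ is a free $B$-module with basis $1,t,\dots,t^{p-1}$. Thus $A\cong B[T]/(T^p-s)$, and $D$ acts as $d/dT$. The variety $U$ is smooth. The sheaf $\cO_Z(1)|_U$ is invertible, its $m$-th power is $\cO_Z(m)|_U$, and its pull-back is the restriction of $\cO_{\PP^N}(1)$.
\end{Lem}

\begin{proof}
Suppose that $D^{r+1}a=0$, with $0\le r<p$. Then $D^ra\in B$, and $a-t^rD^r(a)/r!$ is killed by $D^r$. By induction on $r$, the elements $1,\dots,t^{p-1}$ span $A$ over $B$. Applying $D^r$ to a relation $\sum_{m\le r}b_mt^m=0$ gives $r!\,b_r=0$, so they are independent.

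It follows that $B\to A$ is faithfully flat. As $A$ is regular, so is $B$, and hence $U$ is smooth. By \eqref{eq:local}, the module of sections of $\cO_Z(m)$ on the chart is $B\lambda^m$. This gives the remaining claims.
\end{proof}

Let $z$ be a point of the chart, with maximal ideals $\fm\subset A$ and $\fn\subset B$. Subtracting a constant from $t$ changes neither \eqref{eq:local} nor Lemma~\ref{lem:local}, and it leaves $ds\in\Omega^1_B$ unchanged. When working at $z$, we may therefore assume that $t\in\fm$.

\begin{Lem}\label{lem:cotangent}
With this normalization, $s\notin\fn^2$ and $B\cap\fm^2=ks+\fn^2$.
\end{Lem}

\begin{proof}
The presentation $A\cong B[T]/(T^p-s)$ gives
\[
\fm/\fm^2\cong\fn/(ks+\fn^2)\oplus kt .
\]
This proves the second claim. The first follows because $\fm/\fm^2$ and $\fn/\fn^2$ both have dimension $N$.
\end{proof}

\subsection*{A twisted one-form}
A $p$-th power in $A$ need not be a $p$-th power in $B$, so its differential on $Z$ can be nonzero. These differentials span a line bundle.

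\begin{Prop}\label{prop:sigma}
There is a unique morphism $\sigma\colon\cO_Z(p)|_U\to\Omega^1_U$ such that
\begin{equation}\label{eq:sigma}
\sigma\bigl((\delta a)^p\bigr)=d(a^p)
\end{equation}
for every local function $a$ on $\PP^N\setminus\Sigma$. It vanishes nowhere.
\end{Prop}

\begin{proof}
On a chart, \eqref{eq:sigma} for $a=t$ forces $\sigma(\lambda^p)=ds$. Define $\sigma$ on the chart by this formula. If $a=\sum b_mt^m$ with $b_m$ local functions on $U$, then $a^p=\sum b_m^ps^m$. Therefore
\[
d(a^p)=\sum m\,b_m^p\,s^{m-1}\,ds=(Da)^p\,ds=\sigma\bigl((\delta a)^p\bigr).
\]
So \eqref{eq:sigma} holds on the chart. By uniqueness, the local definitions agree on overlaps. By Lemma~\ref{lem:cotangent}, the form $ds$ vanishes nowhere.
\end{proof}

\subsection*{Invariant forms of degree $2p$}
Let
\[
W=H^0(Z,\cO_Z(2p))=\{f\in S_{2p}:\delta f=0\}.
\]
It contains $\delta^{p-1}g$ for every $g\in S_{p+1}$, and $q^p$ for every $q\in S_2$.

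\begin{Prop}\label{prop:jets}
For every point $z\in U$, the map $W\to B/\fn^2$, $f\mapsto f/\lambda^{2p}$, is surjective.
\end{Prop}

\begin{proof}
Forms of degree $e$ on $\PP^N$ have arbitrary $e$-jets at any point. In other words, the map $S_e\to A/\fm^{e+1}$, $g\mapsto g/\lambda^e$, is surjective.

Let $b\in B$. Choose $g\in S_{p+1}$ with
\[
g/\lambda^{p+1}\equiv b\,t^{p-1}/(p-1)!\pmod{\fm^{p+2}},
\]
and put $f=\delta^{p-1}g\in W$. Since $D^{p-1}(\fm^{p+2})\subset\fm^3$, formula \eqref{eq:local} gives
\[
f/\lambda^{2p}=D^{p-1}(g/\lambda^{p+1})\equiv b\pmod{\fm^2}.
\]
Both sides lie in $B$, so by Lemma~\ref{lem:cotangent} they agree modulo $ks+\fn^2$.

It remains to show that the class of $s$ is in the image. Choose $q\in S_2$ with $q/\lambda^2=t+u$ and $u\in\fm^2$. Write $u=\sum a_la'_l$ with $a_l,a_l'\in\fm$. Then $u^p=\sum a_l^p(a_l')^p\in\fn^2$. Hence $q^p/\lambda^{2p}=s+u^p\equiv s\pmod{\fn^2}$.
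\end{proof}

\section{Smooth divisors in the quotient}\label{sec:divisors}

We now define the varieties of the main theorems and compute their canonical class.

\begin{PropDef}\label{prop:X}
Let $f\in W$ be general. Let $Y\subset\PP^N$ be the hypersurface $f=0$, and let $X\subset U$ be the zero scheme of $f$ as a section of $\cO_Z(2p)|_U$.
\begin{enumerate}[{\rm (a)}]
\item The hypersurface $Y$ is disjoint from $\Sigma$, and $X$ is a smooth projective variety of dimension $n$.
\item The morphism $\pi\colon Y\to X$ is finite and flat of degree $p$. The line bundle $L:=\cO_Z(1)|_X$ is ample, with $\pi^*L\cong\cO_Y(1)$ and $L^n=2$.
\item The morphism $\sigma_X\colon L^p\to\Omega^1_X$ induced by $\sigma$ vanishes at only finitely many points.
\end{enumerate}
\end{PropDef}

\begin{proof}
The space $W$ contains every $x_i^{2p}$, so a general $f$ does not vanish at any point of the finite set $\Sigma$. Then $Y=\pi^{-1}(X)$ as schemes, and $X$ is closed in $Z$. Hence $X$ is projective of dimension $n$. It is connected because $Y$ is.

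Let $J$ be the bundle of first-order jets of $\cO_Z(2p)|_U$. It has rank $N+1$, and $W\otimes\cO_U\to J$ is surjective by Proposition~\ref{prop:jets}. The total space of the kernel has dimension
\[
N+\dim W-(N+1)<\dim W,
\]
so it does not dominate $W$. Thus the jet of a general $f$ vanishes nowhere on $U$, and $X$ is smooth. This proves (a).

By Lemma~\ref{lem:local}, the morphism $Y\to X$ is finite and flat of degree $p$, and $\pi^*L\cong\cO_Y(1)$. So $L$ is ample, and $p\,L^n=\deg Y=2p$. This proves (b).

For (c), consider the line subbundle
\[
\sigma\bigl(\cO_Z(p)|_U\bigr)\otimes\cO_Z(2p)\subset\Omega^1_U\otimes\cO_Z(2p)\subset J .
\]
The morphism $\sigma_X$ vanishes at $z\in X$ exactly when the jet of $f$ at $z$ lies in this subbundle. Its preimage in $W\otimes\cO_U$ is a subbundle of corank $N$, whose total space has dimension $\dim W$. The projection of that total space to $W$ has finite general fiber.
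\end{proof}

For the rest of the paper, $X$, $Y$ and $L$ are as in Proposition~\ref{prop:X}. Since $\delta f=0$, the derivation induces $\cO_X$-linear maps $\delta\colon\pi_*\cO_Y(j)\to\pi_*\cO_Y(j+1)$. On a chart, after trivializing by powers of $\lambda$, each of them is the operator
\begin{equation}\label{eq:ddt}
\frac{d}{dt}\qquad\text{on}\qquad \cO_X\oplus\cO_X\,t\oplus\dots\oplus\cO_X\,t^{p-1}.
\end{equation}
In particular, the kernel of $\delta$ on $\pi_*\cO_Y(j)$ is $L^j$.

\begin{Lem}\label{lem:filtration}
For $0\le r\le p$, let $E_r\subset\pi_*\cO_Y$ be the kernel of $\delta^r$. Then $E_r$ is a vector bundle of rank $r$, we have $E_p=\pi_*\cO_Y$, and $E_{r+1}/E_r\cong L^r$ for $r<p$.
\end{Lem}

\begin{proof}
By \eqref{eq:ddt}, the elements $1,\dots,t^{r-1}$ form a local basis of $E_r$. The map $\delta^r\colon E_{r+1}\to L^r$ sends $t^r$ to the generator $r!\,\lambda^r$, and its kernel is $E_r$.
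\end{proof}

\begin{Prop}\label{prop:canonical}
The variety $X$ has Picard rank one, and $K_X$ is numerically equivalent to $(3p-3-n)L$. In particular, $X$ is Fano if $n\ge3p-2$.
\end{Prop}

\begin{proof}
Let $M$ be a line bundle on $X$. By Theorem~\ref{thm:lefschetz} we have $\pi^*M\cong\cO_Y(a)$ for some $a\in\Z$. As $\pi$ is finite and surjective, $M$ is numerically equivalent to $L^a$.

The dualizing sheaf of $Y$ is $\cO_Y(2p-n-2)$. The projection formula and duality for the finite morphism $\pi$ give
\[
E_p\otimes L^{2p-n-2}\cong\pi_*\omega_Y\cong E_p^\vee\otimes\omega_X .
\]
By Lemma~\ref{lem:filtration}, $\det E_p\cong L^{p(p-1)/2}$. Taking determinants yields $\omega_X^{p}\cong L^{p(3p-3-n)}$.
\end{proof}

\section{A stable bundle with negative discriminant}\label{sec:bundle}

Let $E=E_2$. By Lemma~\ref{lem:filtration}, there is an exact sequence
\begin{equation}\label{eq:extension}
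0\to\cO_X\to E\to L\to0 .
\end{equation}

\begin{Prop}\label{prop:stable}
The bundle $E$ is slope-stable, and $\Delta(E)\cdot L^{n-2}=-2$. Moreover, $H^1(X,L^{-1})\ne0$.
\end{Prop}

\begin{proof}
By \eqref{eq:extension} we have $c_1(E)=L$ and $c_2(E)=0$. As $L^n=2$, this gives $\mu(E)=1$ and $\Delta(E)\cdot L^{n-2}=-2$.

Let $F\subset E$ be a subsheaf of rank one. Its double dual is a line bundle $M\subset E$ of the same slope. By adjunction, the inclusion $M\subset E\subset\pi_*\cO_Y$ corresponds to a nonzero morphism $\pi^*M\to\cO_Y$. Write $\pi^*M\cong\cO_Y(a)$. Then
\[
(S/fS)_{-a}=H^0(Y,\cO_Y(-a))\ne0,
\]
so $a\le0$. Thus $\mu(F)=2a\le0<\mu(E)$, and $E$ is stable. In particular, the extension \eqref{eq:extension} does not split, so its class in $H^1(X,L^{-1})$ is nonzero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
Since $n\ge3p-2\ge4$, the construction applies. Combine Propositions~\ref{prop:X}, \ref{prop:canonical} and~\ref{prop:stable}.
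\end{proof}

\begin{Rem}\label{rem:tilt}
Tilt-stability \cite{BMT} is defined, up to normalization, by the function
\[
Z_{\alpha,\beta}=\tfrac12\alpha^2L^n\ch_0^\beta-L^{n-2}\ch_2^\beta+\sqrt{-1}\,L^{n-1}\ch_1^\beta,
\qquad \ch^\beta=e^{-\beta L}\ch,
\]
on a tilt of the category of coherent sheaves. For $\beta=\frac12$ the tilted heart contains $E[1]$, and $Z_{\alpha,1/2}(E[1])=\frac12-2\alpha^2$. For $0<\alpha<\frac12$ this is a positive real number. So $Z_{\alpha,1/2}$ is not a weak stability function in that range.
\end{Rem}

\section{Cohomology and rational curves}\label{sec:cohomology}

The remaining input for Theorems~\ref{thm:main2} and~\ref{thm:main3} is the cohomology of $\cO_X$. We compute it from the action of $\delta$ on the polynomial ring.

\subsection*{The structure sheaf}
Let $\Lambda=k[\delta]/(\delta^p)$, with $\delta$ of degree one. To a graded $\Lambda$-module $M$ we attach the complex
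\[
C(M)\colon\qquad \cdots\to M_0\xrightarrow{\ \delta\ }M_1\xrightarrow{\delta^{p-1}}M_p\xrightarrow{\ \delta\ }M_{p+1}\xrightarrow{\delta^{p-1}}M_{2p}\to\cdots .
\]
Here $M_{ap}$ is in cohomological degree $2a$ and $M_{ap+1}$ is in cohomological degree $2a+1$, for $a\in\Z$. The functor $C$ is exact.

\begin{Lem}\label{lem:acyclic}
The cohomology of $C(S)$ is $k$, concentrated in degree zero.
\end{Lem}

\begin{proof}
In one variable we have $\delta(x^j)=jx^{j+1}$. For each $b\ge0$, the monomials $x^{bp+1},\dots,x^{bp+p}$ therefore span a free $\Lambda$-module of rank one. So $k[x]$ is the direct sum of the trivial module $k$ and the free module $xk[x]$.

The algebra $\Lambda$ is a Hopf algebra in which $\delta$ is primitive, so the tensor product of a free module with any module is free. Since $S=\bigotimes k[x_i]$, it follows that $S=k\oplus S_{>0}$ with $S_{>0}$ free. On a free module, $\Ker\delta=\im\delta^{p-1}$ and $\Ker\delta^{p-1}=\im\delta$. Hence $C(S_{>0})$ is exact.
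\end{proof}

\begin{Prop}\label{prop:cohomology}
Assume $n\ge2p-1$. Then $H^i(X,\cO_X)\cong k$ for $i=0,3$, and $H^i(X,\cO_X)=0$ otherwise.
\end{Prop}

\begin{proof}
By \eqref{eq:ddt}, the following sequence of sheaves on $X$ is exact:
\[
0\to\cO_X\to\pi_*\cO_Y\xrightarrow{\ \delta\ }\pi_*\cO_Y(1)\xrightarrow{\delta^{p-1}}\pi_*\cO_Y(p)\xrightarrow{\ \delta\ }\pi_*\cO_Y(p+1)\to\cdots .
\]
The hypersurface $Y\subset\PP^{n+1}$ has degree $2p\le n+1$. So for $j\ge0$ the sheaf $\cO_Y(j)$ has no higher cohomology, and its space of sections is $(S/fS)_j$. The sequence is thus an acyclic resolution of $\cO_X$, and
\[
H^i(X,\cO_X)=H^i\bigl(C(S/fS)\bigr).
\]
Multiplication by $f$ commutes with $\delta$ and raises degrees by $2p$. It gives an exact sequence of complexes
\[
0\to C(S)[-4]\to C(S)\to C(S/fS)\to0 .
\]
By Lemma~\ref{lem:acyclic}, the first two complexes have cohomology $k$ in degrees $4$ and $0$ respectively, and no other cohomology. The long exact sequence proves the claim.
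\end{proof}

\subsection*{Proof of Theorem~\ref{thm:main2}}
Part (a) is Proposition~\ref{prop:X}(c). Part (c) is Proposition~\ref{prop:cohomology}, which applies because $3p-2\ge2p-1$.

For (b), let $\varphi\colon\PP^1\to X$ be non-constant. Its image is not contained in the finite zero locus of $\sigma_X$, so $\varphi^*L^p\to\varphi^*\Omega^1_X$ is nonzero. As $L$ is ample, $\varphi^*\Omega^1_X$ has a line bundle summand of degree at least $p$. Hence $\varphi^*T_X$ has a summand of degree at most $-p$, and $\varphi$ is not free. \qed

\subsection*{Proof of Theorem~\ref{thm:main3}}
Take $p=2$ and $n=3$. By Proposition~\ref{prop:canonical}, $X$ has Picard rank one and $\omega_X$ is numerically trivial. By Proposition~\ref{prop:cohomology}, we have $H^1(X,\cO_X)=H^2(X,\cO_X)=0$ and $H^3(X,\cO_X)\cong k$. Serre duality gives $H^0(X,\omega_X)\ne0$, so $\omega_X\cong\cO_X$.

Proposition~\ref{prop:stable} gives the failure of Bogomolov's inequality and the non-vanishing of $H^1(X,L^{-1})$. Finally, $x_0^2$ is a nonzero section of $L^2$, and $\sigma_X$ is injective as a morphism of sheaves. So $\sigma_X(x_0^2)$ is a nonzero one-form. \qed

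\subsection*{Further consequences}

\begin{Cor}\label{cor:applications}
Let $n\ge3p-2$.
\begin{enumerate}[{\rm (a)}]
\item The variety $X$ is not the special fiber of a smooth proper scheme over a discrete valuation ring of characteristic zero.
\item The variety $X$ does not lift to $W_2(k)$.
\item We have $\dim H^0(X,\Omega^1_X)\ge n+2$.
\end{enumerate}
\end{Cor}

\begin{proof}
In (a), the generic fiber would be Fano, as ampleness is an open condition. By Kodaira vanishing it would have $\chi(\cO)=1$. But $\chi(\cO_X)=0$.

If $X$ lifted to $W_2(k)$, then $H^j(X,L^{-1})$ would vanish for $j<\min(n,p)$, by \cite[Corollaire~2.8]{DI}. This contradicts Proposition~\ref{prop:stable} and proves (b).

For (c), the sections $x_0^p,\dots,x_{n+1}^p$ of $L^p$ are linearly independent, because $f$ has degree $2p$. Now apply the injective morphism $\sigma_X$.
\end{proof}

\begin{Ex}[$p=2$, $n=4$]
By Lemma~\ref{lem:acyclic} we have $W=\delta(S_3)$. So $Y\subset\PP^5$ is the quartic
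\[
\sum_{i<j<l}c_{ijl}\,x_ix_jx_l(x_i+x_j+x_l)+q^2=0,
\]
with general scalars $c_{ijl}$ and a general quadric $q$. Its quotient $X$ is a smooth Fano fourfold with $K_X^4=2$.

In this case the equality $\chi(\cO_X)=0$ can be checked without Proposition~\ref{prop:cohomology}. We have $E=\pi_*\cO_Y$, so twisting \eqref{eq:extension} by $L^{-1}$ gives
\[
\chi(L^{-1})+\chi(\cO_X)=\chi(\cO_Y(-1))=0 .
\]
On the other hand, $L^{-1}$ is numerically equivalent to $\omega_X$. Riemann--Roch and Serre duality then give $\chi(L^{-1})=\chi(\omega_X)=\chi(\cO_X)$.
\end{Ex}

\end{document}
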